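\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[margin=1.25in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\mld}{\operatorname{mld}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bx}{\mathbf{x}}
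\newcommand{\by}{\mathbf{y}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ol}{\overline}

\title[Minimal log discrepancies in positive characteristic]
{Shokurov's bound for minimal log discrepancies in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In positive characteristic, the minimal log discrepancy of a strongly $F$-regular singularity is at most its dimension. The same holds for every klt singularity which has a log resolution.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The minimal log discrepancy is a basic invariant of singularities in birational geometry, and its behaviour is closely tied to termination of flips \cite{Sho04}.
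Larger values indicate milder singularities, and a smooth closed point of an $n$-dimensional variety has the value $n$.
Shokurov conjectured that no singularity does better \cite{Sho88}:
\begin{equation}\label{e conj}
\mld_\eta(X,B)\leq \dim \MO_{X,\eta}
\end{equation}
for every pair $(X,B)$ and every non-generic point $\eta\in X$.
The weaker assertion that some bound exists in each dimension is called the boundedness conjecture (cf.\ \cite{Kaw11}).

This article concerns the case of positive characteristic.
The minimal model program is not available there in high dimensions, and even a smooth Fano variety may have no free rational curve \cite{WW26}.
Nevertheless, we prove (\ref{e conj}) for the following singularities, with no restriction on the dimension or on the characteristic.

\begin{thm}[Lemma \ref{l uniform}, Corollary \ref{c mld}]\label{intro mld}
Let $(X,B)$ be a pair over an algebraically closed field $k$ of characteristic $p>0$, and let $\eta\in X$ be a non-generic point.
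Suppose that one of the following holds on a neighbourhood of $\eta$.
\begin{enumerate}
\item[(a)] $X$ is strongly $F$-regular.
\item[(b)] There is a divisor $B_0$ such that $(X,B_0)$ is klt and has a log resolution.
\end{enumerate}
Then some prime divisor over $X$ with centre $\eta$ has log discrepancy at most $\dim\MO_{X,\eta}$ with respect to $(X,B)$.
In particular, $\mld_\eta(X,B)\leq\dim\MO_{X,\eta}$.
\end{thm}

\noindent
The singularity need not be isolated or $\Q$-Gorenstein, and the residue field of $\eta$ may be imperfect.
Conditions (a) and (b) enter only through a uniform version of the klt condition (Definition \ref{d uniform}).

The geometric content of the proof is the following local analogue of the existence of rational curves in the smooth locus of a log Fano variety.

\begin{thm}[Lemma \ref{l uniform}, Corollary \ref{c germ}]\label{intro germ}
Let $X$ be a normal variety over $k$ which satisfies {\rm (a)} or {\rm (b)} near a closed point $o$.
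Then there is a $k$-morphism $\Spec k[[s,t]]\to X$ which sends the closed point to $o$ and every other point into the smooth locus of $X$.
\end{thm}

\begin{rem}
Shokurov also predicted that equality in (\ref{e conj}) forces $X$ to be smooth at $\eta$. We do not prove this.
For log canonical singularities which are not of klt type, we obtain (\ref{e conj}) only under an additional hypothesis (Remark \ref{r lc}).
\end{rem}

\subsection{Proof of Theorem \ref{intro mld}}

Let us explain why Theorem \ref{intro germ} gives the bound at a closed point $o$ of an $n$-dimensional variety.
Regard $\Spec k[[s,t]]\to X$ as a family of discs with parameter $s$.
The special disc passes through $o$, and the general one avoids the singular locus.
Discs of the latter kind are unobstructed, so they form a space $D$ of the expected dimension.
By Krull's theorem, passing through $o$ at $t=0$ imposes at most $n$ conditions on $D$.
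On the other hand, arcs which define a divisorial valuation $v$ have codimension at least the log discrepancy of $v$.
Comparing the two estimates, we get $\mld_o(X,B)\leq n$.
The dimensions are counted in Drinfeld's finite-dimensional models of spaces of discs (Section \ref{s discs}).

\subsection{Proof of Theorem \ref{intro germ}}

There is always a \emph{singular} surface $S\to X$ through $o$ which meets $\Sing X$ in finitely many points.
We view $S$ as a family of curves, and choose a function $g$ on $S$ outside whose zero locus the family is smooth.
The argument has three stages.
\begin{enumerate}
\item Compose $S\to X$ with a high power of Frobenius. The resulting curve has a point whose image is much closer to $o$ than the point itself is to $\{g=0\}$.
\item This property says that a high power of $g$ is not integral over a certain ideal with boundedly many generators. It therefore persists on a locus of bounded codimension in the space of all maps. By the klt condition, the maps in this locus have bounded complexity, whatever power of Frobenius was used.
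\item Restrict such a map to a small disc on which $g$ does not vanish. We obtain discs in the smooth locus of $X$, of bounded complexity, whose centres are arbitrarily close to $o$ relative to their size. By the Nullstellensatz, some limit of discs in the smooth locus passes through $o$.
\end{enumerate}
The details are given in Section \ref{s main}.
Neither generic smoothness nor any vanishing theorem is used.

\subsection{Related results}

We recall earlier work on the bound and the origins of the tools.

\medskip

{\em Characteristic zero.}
The inequality (\ref{e conj}) follows from Ambro's lower semicontinuity conjecture, which he proved for threefolds and for toric varieties \cite{Amb99} (see also \cite{Mar96}).
Ein and Musta\c{t}\u{a} proved it for local complete intersections \cite{EM04}.
Kawakita studied the boundedness conjecture by means of the Riemann--Roch theorem \cite{Kaw11}.
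Li and Zhou obtained (\ref{e conj}) for isolated Fano cone singularities by using orbifold rational curves \cite{LZ25}.

\medskip

{\em Positive characteristic.}
Ishii and Reguera treated the corresponding problem for Mather--Jacobian log discrepancies \cite{IR17}.
These agree with the usual ones on local complete intersections, but can be much smaller on other varieties.
Resolution of singularities in positive characteristic has recently been announced (see \cite{JS26}). We do not use these announcements.

\medskip

{\em Methods.}
Our spaces of discs are variants of the models introduced by Drinfeld \cite{Dri02} for the theorem of Grinberg and Kazhdan \cite{GK00}.
The use of Frobenius to overcome the genus of a curve is due to Mori \cite{Mor79}.
Curves of higher genus in the smooth locus also serve as a substitute for rational curves in \cite{JLR25}.
Lemma \ref{l arc} is a form of the change of variables formula of \cite{DL99} and \cite{ELM04}, and Lemma \ref{l Rees} is a form of McAdam's theorem \cite{McA80}.

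\section{Preliminaries}

\subsection{Notation}

The following conventions are in force throughout.
\begin{enumerate}
\item The base field $k$ is algebraically closed of characteristic $p>0$. All rings and morphisms are over $k$. The smooth locus of a variety $X$ is denoted by $X_{\sm}$.
\item A {\em pair} $(X,B)$ consists of a normal variety $X$ and an effective $\R$-divisor $B$ such that $K_X+B$ is $\R$-Cartier.
\item A {\em divisorial valuation over $X$} is $v=\mu\ord_E$, where $\mu\in\Z_{>0}$ and $E$ is a prime divisor on a normal variety $Y$ with a birational morphism $\psi:Y\to X$. Its {\em centre} is the image of the generic point of $E$, and its {\em log discrepancy} is
\[
A_{X,B}(v):=\mu\bigl(1+\ord_E(K_Y-\psi^*(K_X+B))\bigr).
\]
The trivial valuation has log discrepancy $0$.
\item $\mld_\eta(X,B)$ is the infimum of $A_{X,B}(\ord_E)$ over all $E$ with centre $\eta$.
\item A {\em DVR} is always complete. Its valuation is denoted by $\nu$ and a uniformiser by $\varpi$, so that $\nu(\varpi)=1$ and $\nu(0)=\infty$. Given a point of a scheme with values in a DVR, we apply $\nu$ to functions and ideals on the scheme by pulling them back.
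\item For a point $z$ of a scheme of finite type, $\dim z$ is the dimension of its closure.
\end{enumerate}

\subsection{Uniformly klt pairs}

\begin{dfn}\label{d uniform}
A pair $(X,B_0)$ with $X$ affine is {\em uniformly klt} if, for every nonzero $\varphi\in\MO(X)$, there is $\epsilon>0$ such that
\[
A_{X,B_0}(v)\geq\epsilon\, v(\varphi)
\]
for all divisorial valuations $v$ over $X$.
This property passes to affine open subsets.
A normal variety is {\em of uniformly klt type} at a point if an affine neighbourhood of the point underlies a uniformly klt pair.
\end{dfn}

\begin{lem}\label{l uniform}
Under either condition of Theorem \ref{intro mld}, $X$ is of uniformly klt type at $\eta$.
\end{lem}

\begin{proof}
Shrink $X$ to an affine neighbourhood of $\eta$ on which the condition holds, and let $0\neq\varphi\in\MO(X)$.

In case (a), there is a $\Q$-divisor $B_0$ such that $(X,B_0)$ is a strongly $F$-regular pair, and $(X,B_0+\epsilon\dv\varphi)$ remains strongly $F$-regular for small rational $\epsilon>0$ \cite[Theorem 4.3 and Corollary 6.1]{SS10}.
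The latter pair is klt by \cite[Theorem 3.3]{HW02}, which gives the required inequality.

In case (b), let $W\to X$ be a log resolution of $(X,B_0)$.
The crepant pullback of $B_0$ is at most $(1-\epsilon_0)\Sigma$ for some $0<\epsilon_0<1$ and some reduced simple normal crossing divisor $\Sigma$.
Since $(W,\Sigma)$ is log canonical, $A_{X,B_0}\geq\epsilon_0A_{W,0}$.
Let $m>0$ bound the multiplicities of $\varphi$ at the closed points of $W$.
For each power $q$ of $p$, the function $\varphi^{\lfloor(q-1)/m\rfloor}$ has multiplicity less than $q$ everywhere.
Hence $(W,\frac1m\dv\varphi)$ is $F$-pure by Fedder's criterion, and so it is log canonical \cite[Theorem 3.3]{HW02}.
We may take $\epsilon=\epsilon_0/m$.
\end{proof}

\subsection{Arcs and log discrepancies}

Let $(X,B)$ be a pair of dimension $n$, and let $\pi=(x_1,\ldots,x_n):X\to\A^n$ be finite and generically \'etale.
We use the effective canonical divisor
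\[
K:=\dv(dx_1\wedge\cdots\wedge dx_n).
\]
Consider an arc $\alpha:\Spec\Omega[[\tau]]\to X$, where $\Omega$ is a field.
Let $\Omega_m\subset\Omega$ be the field generated over $k$ by the $nm$ coefficients of $\pi\circ\alpha$ modulo $\tau^m$.
The integers $nm-\operatorname{trdeg}_k\Omega_m$ are non-negative and non-decreasing in $m$.
Denote their supremum by $c(\alpha)$.

\begin{lem}\label{l arc}
Suppose that $c(\alpha)<\infty$.
Then $\alpha$ is dominant, the valuation $v:=\ord_\tau\circ\,\alpha^*$ is trivial or divisorial, and
\[
A_{X,B}(v)+v(K+B)\leq c(\alpha).
\]
\end{lem}

\begin{proof}
For large $m$, the coefficients of $\pi\circ\alpha$ in degrees at least $m$ are algebraically independent over $\Omega_m$.
A polynomial vanishing at $\pi\circ\alpha$ thus vanishes on $\pi\circ\alpha+\tau^m\Omega[[\tau]]^n$, and so it is zero.
Hence $\alpha$ is dominant.

Let $\psi:Y\to\A^n$ be a generically \'etale morphism from a smooth variety, and let $\beta$ be an arc on $Y$ with $\psi\circ\beta=\pi\circ\alpha$.
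Let $j$ be the order along $\beta$ of the Jacobian determinant of $\psi$, and let $\mu$ be the order along $\beta$ of a smooth divisor $E\subset Y$, possibly empty.
We claim that
\begin{equation}\label{e jets}
j+\mu\leq c(\alpha).
\end{equation}
Take $m>2j+\mu$.
The jets on $Y$ modulo $\tau^m$ with these two orders form a set of dimension at most $nm-\mu$.
In \'etale coordinates, adding $\tau^{m-j}\xi$ to such a jet preserves both orders and changes its image by $\tau^{m-j}d\psi(\xi)$.
The kernel of $d\psi$ modulo $\tau^j$ has dimension $j$.
So the image of this set among the jets on $\A^n$ has dimension at most $nm-\mu-j$, which proves (\ref{e jets}).

Suppose that $v$ is non-trivial.
Starting from $\A^n$, blow up the closure of the centre of $v|_{k(\A^n)}$ repeatedly, each time after shrinking so that this closure is smooth.
As long as the centre has codimension at least two, $j$ increases strictly.
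By (\ref{e jets}), the centre eventually has codimension one.
Normalising that model in $k(X)$, we see that $v=\mu\ord_E$ for a smooth prime divisor $E$ on a smooth variety $Y$ birational over $X$.
Then $A_{X,B}(v)=\mu+j-v(K+B)$, and (\ref{e jets}) gives the inequality.
\end{proof}

\subsection{Rees valuations}

\begin{lem}\label{l Rees}
Let $T$ be an affine variety, let $\varphi\in\MO(T)$, and let $\fb\subset\MO(T)$ be a nonzero ideal generated by $\ell$ elements.
Suppose that $\nu(\fb)>\nu(\varphi)$ for some point of $T$ with values in a DVR.
Then the same inequality holds for some dominant morphism $\Spec V\to T$, where $V$ is a DVR whose closed point maps to a point of codimension at most $\ell$.
\end{lem}

\begin{proof}
Let $T'\to T$ be the normalised blowup of $\fb$, and write $\fb\MO_{T'}=\MO_{T'}(-F)$.
The given point lifts to $T'$ after a finite extension of its fraction field, so $\varphi$ is not a section of $\MO_{T'}(-F)$.
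As $T'$ is normal, $\ord_E(\fb)>\ord_E(\varphi)$ for some component $E$ of $F$.
The fibres of $T'\to T$ have dimension at most $\ell-1$, and hence the image of $E$ has codimension at most $\ell$.
Let $V$ be the completed local ring of $T'$ at the generic point of $E$.
\end{proof}

\section{Spaces of discs}\label{s discs}

\subsection{Construction}\label{ss setup}

Let $X$ be a normal affine variety of dimension $n\geq2$.
Let $B_0$ and $B_1$ be effective $\R$-divisors with $K_X+B_0\sim_\R0$ and $K_X+B_1\sim_\R0$.
In this section, $B$ stands for either of them.

Fix a finite generically \'etale morphism $\pi=(x_1,\ldots,x_n):X\to\A^n$, and define $K$ as above.
Write $\MO(X)=k[x_1,\ldots,x_n,y_1,\ldots,y_r]/I$.
Choose $f_1,\ldots,f_r\in I$ which generate $I$ at the generic point of $X$.
Then $\det(\partial f_i/\partial y_j)\notin I$.
Fix a polynomial $\delta\notin I$ with the following properties.
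\begin{itemize}
\item $\delta$ is a multiple of $\det(\partial f_i/\partial y_j)$, and $\delta I\subset(f_1,\ldots,f_r)$.
\item Each of $K+B_0$ and $K+B_1$ is a real linear combination of divisors $\dv\varphi$, where $\varphi$ divides $\delta$ in $\MO(X)$.
\end{itemize}
The zero locus of $\delta$ in $X$ contains $\Sing X$ and the supports of $K$, $B_0$ and $B_1$.

\begin{dfn}
A {\em source} is a finite free $k[s,t]$-algebra $\Lambda$ such that $\Lambda/s\Lambda$ is generically \'etale over $k[t]$.
Its rank is denoted by $b$.
The ring $(\Lambda/s\Lambda)\otimes_{k[t]}k[[t]]$ is reduced, and $\kappa(\Lambda)$ denotes its colength in its normalisation.
\end{dfn}

Fix a source $\Lambda$ and a basis of it.
For a $k[s,t]$-algebra $\MO$, we write a point of $\A^{n+r}(\Lambda\otimes_{k[s,t]}\MO)$ as $(\bx,\by)\in\MO^{nb}\times\MO^{rb}$.
The equations $f_i$ become a vector $\bff$ of $rb$ polynomials in $s,t,\bx,\by$.
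Put
\[
\bJ:=\partial\bff/\partial\by,\qquad \bd:=t\cdot\Nm(\delta),
\]
where $\Nm$ is the norm from $\Lambda\otimes\MO$ to $\MO$.
Since $\det\bJ=\Nm(\det(\partial f_i/\partial y_j))$ divides $\bd$, we can fix a polynomial matrix $\bM$ with $\bM\bJ=\bJ\bM=\bd\cdot\mathrm{id}$.

\begin{dfn}\label{d Z}
For an integer $e\geq1$ and a ring $A$, let $Z_e(A)$ be the set of tuples $(s,Q,\bx,\by)$, where $s\in A$, $Q\in tA[t]$ is monic of degree $e$,
\[
\bx\in(A[t]/Q^3)^{nb},\qquad \by\in(A[t]/Q^2)^{rb},
\]
and the following conditions are satisfied.
\begin{enumerate}
\item $\bd(\bx,\by)=Qu$, where $u$ is invertible modulo $Q$.
\item $(\bM\bff)(\bx,\by)\equiv0\pmod{Q^3}$.
\end{enumerate}
\end{dfn}

These conditions do not depend on the representatives of $\bx$ and $\by$.
Indeed, they imply $\bff\equiv0\pmod{Q^2}$, because $\bd\bff=\bJ\bM\bff$.
Hence replacing $\by$ by $\by+Q^2\bw$ changes $\bM\bff$ by $Q^2\bd\bw$ modulo $Q^3$, which is zero.

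Take as coordinates $s$ and the coefficients of $Q$ and of the representatives of $\bx,\by$ of smallest degree.
The determinant $\Res$ of multiplication by $u$ on $A[t]/Q$ is a polynomial in these coordinates.
Thus $Z_e$ is a closed subscheme of the open subset $\{\Res\neq0\}$ of an affine space.

For $z\in Z_e(A)$, let $\MO_z$ be the $Q$-adic completion of $A[t]$, and put $\Lambda_z:=\Lambda\otimes_{k[s,t]}\MO_z$.

\begin{lem}\label{l lift}
Let $z\in Z_e(A)$.
For each lift $\widetilde\bx\in\MO_z^{nb}$ of $\bx$, there is a unique lift $\widetilde\by\in\MO_z^{rb}$ of $\by$ with $\bff(\widetilde\bx,\widetilde\by)=0$.
This solution defines a morphism $\Gamma:\Spec\Lambda_z\to X$, and $\Gamma^*\delta$ divides $Q$.
\end{lem}

\begin{proof}
Choose any lift $\by_0$, and put $\bM_0:=\bM(\widetilde\bx,\by_0)$.
By Taylor expansion,
\[
\bM_0\,\bff(\widetilde\bx,\by_0+Q^2\bw)=Q^3\bigl(\mathbf c+u\bw+Q\,\mathbf H(\bw)\bigr),
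\]
where $\mathbf c$ is independent of $\bw$, $u\in\MO_z^\times$, and $\mathbf H$ is polynomial.
Both $Q$ and $\bM_0$ act injectively, so successive approximation gives a unique solution $\bw$.
In $\Lambda_z$, the element $\delta$ divides its norm and hence divides $Q$.
It is thus a non-zero-divisor, and $\delta I\subset(f_1,\ldots,f_r)$ shows that the solution lies on $X$.
\end{proof}

We call $\Gamma$ a {\em lift} of $z$.
Conversely, suppose that $s$ and $Q$ are given, together with a morphism $\Gamma$ over the $Q$-adic completion such that $\bd(\Gamma)$ is $Q$ times a unit.
Then the truncation of $\Gamma$ is a point of $Z_e(A)$.

\begin{dfn}
A point $z\in Z_e$ is {\em good} if $\Spec(\Lambda_z/Q)\to X$ factors through $X_{\sm}$.
This is an open condition.
We denote by $\ol Z_e$ the reduced closure of the set of good points in $Z_e$.
\end{dfn}

\begin{lem}\label{l localise}
Let $V$ be a DVR, and let $z=(s,Q,\bx,\by)\in Z_e(V)$ have good generic point.
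\begin{enumerate}
\item Use Hensel's lemma to write $Q=Q_1Q_2$, where $Q_1$ is monic, $Q_1\equiv t^{e'}\pmod\varpi$ and $Q_2(0)\in V^\times$. Then
\[
(s,\ Q_1,\ \bx\bmod Q_1^3,\ \by\bmod Q_1^2)
\]
belongs to $Z_{e'}(V)$ and has good generic point.
\item If $Q\equiv t^e\pmod\varpi$, then $\MO_z=V[[t]]$, and every lift of $z$ maps $\Spec\Lambda_z[1/\varpi]$ into $X_{\sm}$.
\end{enumerate}
\end{lem}

\begin{proof}
The first assertion holds because $Q_2$ is invertible modulo $Q_1$.
In (2), the equality follows from Weierstrass division.
A point of $\Spec\Lambda_z[1/\varpi]$ with $Q=0$ maps into $X_{\sm}$ by assumption, and at any other point $\delta\neq0$.
\end{proof}

\subsection{Dimension estimates}

\begin{prop}\label{p estimate}
Let $Z'$ be an irreducible component of $\ol Z_e$.
Let $z\in Z'$ be a point of codimension $h$ at which $s=0$ and $Q=t^e$.
Then there are valuations $v_1,\ldots,v_l$ over $X$, each trivial or divisorial, such that
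\[
\sum_iv_i(\delta)=e-1
\qquad\text{and}\qquad
\sum_iA_{X,B}(v_i)\leq h-1+n\,\kappa(\Lambda).
\]
If $\Lambda=k[s,t]$, then $l=1$ and the centre of $v_1$ is the image of $\Spec(\Lambda_z/Q)\to X$.
\end{prop}

\begin{proof}
For a point $z'\in Z_e$ and a factor $\varphi\in\MO(X)$ of $\delta$, put
\[
\lambda_\varphi(z'):=\dim_{k(z')}\Lambda_{z'}/\varphi\Lambda_{z'}.
\]
Write $K+B=\sum_ja_j\dv\varphi_j$ with factors $\varphi_j$ of $\delta$, and put $\rho:=\sum_ja_j\lambda_{\varphi_j}$.

\setcounter{step}{0}

\begin{step}\label{s1 estimate}
The function $\rho$ is locally constant on $Z_e$.
\end{step}

\begin{proof}[Proof of Step \ref{s1 estimate}]
As $\varphi$ divides $Q$, the number $\lambda_\varphi(z')$ is the corank of $\varphi$ on $\Lambda_{z'}/Q$.
So it does not depend on the lift, and it is upper semicontinuous.
By Definition \ref{d Z}(1), we have $\lambda_\varphi+\lambda_{\delta/\varphi}=\lambda_\delta=e-1$.
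Hence both summands are locally constant.
\end{proof}

\begin{step}\label{s2 estimate}
$\dim Z'\geq1+3enb-\rho(z)$.
\end{step}

\begin{proof}[Proof of Step \ref{s2 estimate}]
Let $z'\in Z'$ be a good closed point.
We first check that $Z_e$ is smooth at $z'$.
Let $A'\to A$ be a surjection of Artinian local rings with residue field $k$.
Take a deformation of $z'$ over $A$ and a lift of it.
This lift maps into $X_{\sm}$.
So, after lifting $s$ to $A'$ arbitrarily, it extends to a morphism $\Gamma'$ over $A'$.
By Weierstrass preparation, $\bd(\Gamma')$ is a unit times a unique monic polynomial $Q'$ of degree $e$ which lifts $Q$.
We have $Q'(0)=0$ because $t$ divides $\bd$.
The truncation of $\Gamma'$ is the required deformation over $A'$.

Next we compute the tangent space.
Fix a lift $\Gamma$ of $z'$.
The first order deformations of $(s,\Gamma)$ form an extension of $k$ by $H^0(\Gamma^*T_{X_{\sm}})$.
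The map
\[
d\pi:H^0(\Gamma^*T_{X_{\sm}})\to\Lambda_{z'}^{\,n}
\]
is injective, and its cokernel has length $\deg\Gamma^*K$ \cite[Lemma A.2.6]{Ful98}.
By Lemma \ref{l lift}, these deformations surject onto the tangent space of $Z_e$, and $d\pi$ identifies the kernel with $Q^3\Lambda_{z'}^{\,n}$.
Therefore
\[
\dim Z'=1+3enb-\deg\Gamma^*K.
\]
Every prime divisor in $\{\delta=0\}$ is Cartier on $X_{\sm}$ and pulls back under $\Gamma$ to an effective Cartier divisor.
Since $B\geq0$, we obtain $\deg\Gamma^*K\leq\deg\Gamma^*(K+B)=\rho(z')$.
This equals $\rho(z)$ by Step \ref{s1 estimate}.
\end{proof}

\begin{step}\label{s3 estimate}
There are arcs $\alpha_1,\ldots,\alpha_l$ on $X$ such that
\[
\sum_ic(\alpha_i)\leq3enb-\dim z+n\,\kappa(\Lambda),
\]
and $\sum_i\ord\alpha_i^*\varphi=\lambda_\varphi(z)$ for every factor $\varphi$ of $\delta$.
\end{step}

\begin{proof}[Proof of Step \ref{s3 estimate}]
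On the locus $\{s=0,\ Q=t^e\}$ of $Z_e$, the projection to the coordinates $\bx$ has finite fibres.
Indeed, fix $\widetilde\bx$ with coefficients in an algebraically closed field $\Omega$.
By Lemma \ref{l lift}, distinct values of $\by$ give distinct solutions of $\bff(\widetilde\bx,\cdot)=0$ over $\Omega((t))$ with $\det\bJ\neq0$, and there are only finitely many such solutions.
So the coefficients of $\bx$ at $z$ generate a field of transcendence degree $\dim z$.

Choose a field $\Omega\supset k(z)$ and a lift $\widetilde\bx$ whose coefficients in degrees at least $3e$ are algebraically independent over $k(z)$.
Let $\Gamma$ be the corresponding lift of $z$.
Write the normalisation of $\Lambda_0:=(\Lambda/s\Lambda)\otimes_{k[t]}k[[t]]$ as $\widetilde\Lambda_0=\prod_{i=1}^lk[[\tau_i]]$.
Then $\Gamma$ induces arcs $\alpha_i:\Spec\Omega[[\tau_i]]\to X$.
The formula for $\lambda_\varphi(z)$ holds because $\Lambda_0$ has finite colength in $\widetilde\Lambda_0$.

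For $m\geq3e$, the coefficients of $\widetilde\bx$ modulo $t^m$ generate a field of transcendence degree $\dim z+nb(m-3e)$.
The coefficients of all the $\pi\circ\alpha_i$ modulo $t^m$, which are $nbm$ in number, are obtained from them by the $k$-linear map
\[
(\Lambda_0/t^m)^n\to(\widetilde\Lambda_0/t^m)^n.
\]
Its kernel has dimension at most $n\kappa(\Lambda)$, so the transcendence degree drops by at most $n\kappa(\Lambda)$.
The inequality follows by letting $m\to\infty$.
\end{proof}

Let $v_i$ be the valuation defined by $\alpha_i$.
Then $\sum_iv_i(\delta)=e-1$ and $\sum_iv_i(K+B)=\rho(z)$.
Since $\dim z=\dim Z'-h$, Lemma \ref{l arc} and Steps \ref{s2 estimate} and \ref{s3 estimate} yield
\[
\sum_iA_{X,B}(v_i)+\rho(z)\leq\sum_ic(\alpha_i)\leq\rho(z)+h-1+n\,\kappa(\Lambda).
\]
The last assertion is clear from the construction.
\end{proof}

\subsection{Case $\Lambda=k[s,t]$}

For the source $k[s,t]$, we write $D_e$ instead of $\ol Z_e$.
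The equations do not involve $s$, so $D_e$ is a product with the $s$-line.
Since $Q(0)=0$, evaluation at $t=0$ defines a morphism
\[
\ev:D_e\to X.
\]

\begin{prop}\label{p Krull}
Let $\eta\in X$ be a non-generic point which lies in $\ev(D_e)$ for some $e$.
Then there is a prime divisor $E$ with centre $\eta$ such that $A_{X,B}(\ord_E)\leq\dim\MO_{X,\eta}$.
\end{prop}

\begin{proof}
Take the smallest such $e$, and a component $Z'$ of $D_e$ whose image contains $\eta$.
Let $z$ be a generic point of the fibre of $(s,\ev):Z'\to\A^1\times X$ over $(0,\eta)$.
By Krull's theorem, its codimension $h$ in $Z'$ is at most $1+\dim\MO_{X,\eta}$.

Join the generic point of $Z'$ to $z$ by a DVR.
By Lemma \ref{l localise}(1) and the minimality of $e$, we have $Q=t^e$ at $z$.
As $\kappa(k[s,t])=0$, Proposition \ref{p estimate} gives a valuation $v=\mu\ord_E$ with centre $\eta$ and $A_{X,B}(v)\leq h-1\leq\dim\MO_{X,\eta}$.
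Dividing by $\mu\geq1$ finishes the proof.
\end{proof}

If a point is not in the image of $\ev$, then discs in $X_{\sm}$ cannot come too close to it.

\begin{lem}\label{l distance}
Let $o\in X$ be a closed point with maximal ideal $\fm$, and suppose that $o\notin\ev(D_e)$.
Then there is an integer $N>0$ with the following property.
Let $V$ be a DVR, and let $\gamma:\Spec V[[t]]\to X$ map $\Spec V[[t]][1/\varpi]$ into $X_{\sm}$.
Suppose that
\[
t\,\gamma^*\delta=\varpi^jQ\cdot(\text{a unit}),
\]
where $Q\in V[t]$ is monic and $Q\equiv t^e\pmod\varpi$.
Then the point $\gamma(0)\in X(V)$ satisfies $\nu(\fm)\leq Nj$.
\end{lem}

\begin{proof}
Let $\varphi_1,\ldots,\varphi_m$ generate $\fm$.
By the Nullstellensatz, there is an identity
\[
\Res^{N'}=\sum_ia_i\ev^*\varphi_i
\]
on $D_e$, where $N'>0$ and the $a_i$ are polynomials over $k$ in the coordinates.
By Weierstrass division, $\gamma$ can be truncated to a point of $Z_e$ over $V[1/\varpi]$ with $s=0$ and with all coordinates in $V$.
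This point is good, so it lies on $D_e$.
It satisfies $\nu(\Res)=ej$.
Evaluating the identity, we see that $N:=eN'$ works.
\end{proof}

\section{Discs through klt points}\label{s main}

\subsection{Surjectivity of the evaluation maps}

\begin{thm}\label{t surjective}
In the situation of Subsection \ref{ss setup}, suppose that $(X,B_0)$ is uniformly klt.
Then $X$ is the union of finitely many of the sets $\ev(D_e)$.
\end{thm}

\begin{proof}
Choose $w\in\MO(X)$ which generates $k(X)$ over $k(\A^n)$.
Let $P$ be its minimal polynomial, and let $G\in k[x_1,\ldots,x_n]\setminus\{0\}$ be the discriminant of $P$.
Over $\{G\neq0\}$, the morphism $\pi$ is the \'etale cover defined by $P$.
Fix $\epsilon>0$ such that $A_{X,B_0}(v)\geq\epsilon v(\delta)$ for all divisorial valuations $v$ over $X$, and fix an integer
\[
e_0\geq1+\frac{n+r+1+n\deg G}{\epsilon}.
\]
We show that $X=\bigcup_{e\leq e_0+1}\ev(D_e)$.
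This union is constructible, so it suffices to treat closed points.

Suppose that a closed point $o$ is not in the union.
Its maximal ideal $\fm$ is generated by $n+r$ polynomials $\varphi_1,\ldots,\varphi_{n+r}$.
Choose an integer $N$ which satisfies Lemma \ref{l distance} for all $e\leq e_0+1$, and put
\[
d:=2e_0N.
\]

\setcounter{step}{0}

\begin{step}\label{s1 main}
There are a source $\Lambda$, a morphism $S:=\Spec\Lambda\to X$, and a monic polynomial $P_0$ over $k[s,t]$ with discriminant $g$, with the following properties.
\begin{enumerate}
\item $g(0,t)\neq0$, and $\Lambda$ is the integral closure of $k[s,t]$ in $k(s,t)[w]/P_0$.
\item $\kappa(\Lambda)\leq\deg G$.
\item The preimage of $\Sing X$ in $S$ is finite, and $\delta$ vanishes identically on no component of $\{s=0\}\subset S$.
\item There is a point $\sigma\in S(k[[\tau]])$ with $s=0$, $\nu(t)>0$ and $\nu(\fm)>d\,\nu(g)$.
\end{enumerate}
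\end{step}

\begin{proof}[Proof of Step \ref{s1 main}]
Take a general plane $\Spec k[s,t]\subset\A^n$ with origin $\pi(o)$.
It meets $\pi(\Sing X)$ in a finite set, because $X$ is normal.
We may also assume that the line $\{s=0\}$ lies neither in $\{G=0\}$ nor in $\pi(\{\delta=0\})$.
Let $P_0$ be the restriction of $P$ to the plane, and define $\Lambda$ by (1).
It is Cohen--Macaulay, hence projective and therefore free over $k[s,t]$.
Over $\{g\neq0\}$, the scheme $S$ is the preimage of the plane in $X$.
By integrality, this inclusion extends to a finite morphism $S\to X$, which satisfies (3).

The colength of $k[[t]][w]/P_0(0,t,w)$ in its normalisation is at most $\ord_tg(0,t)$, and the latter is at most $\deg G$.
This gives (2).

By going-down, some curve in $X$ through $o$ dominates the line $\{s=0\}$.
This curve is the image of a component of $\{s=0\}\subset S$.
A branch of that component at a point over $o$ gives $\sigma\in S(k[[\tau]])$ with $s=0$, $\nu(t)>0$, $\nu(\fm)\geq1$ and $\nu(g)<\infty$.

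Finally, take a power $q$ of $p$ with $q>d\,\nu(g)$, and compose $\MO(X)\to\Lambda$ with the $q$-th power map of $\Lambda$.
The composite is $k$-linear if we let $a\in k$ act on $\Lambda$ and on $k[[\tau]]$ as $a^q$.
This twist replaces the coefficients in $k$ of $P_0$ by their $q$-th roots, and it leaves the element $g\in\Lambda$ unchanged.
Thus (1)--(3) and the value $\nu(g)$ are preserved, while now $\nu(\fm)\geq q$.
\end{proof}

From now on, $Z_e$ is formed with this source.
On $\ol Z_e\times_{\Spec k[s]}S$, the representatives of $\bx$ and $\by$ define functions $x_1,\ldots,x_n,y_1,\ldots,y_r$.
The ideal
\[
\fa:=\bigl(\varphi_1(x,y),\ldots,\varphi_{n+r}(x,y),\,Q^2\bigr)
\]
does not depend on the representatives.
A {\em deep point of degree $e$} is a point $(z,\sigma)$ of $\ol Z_e\times_{\Spec k[s]}S$, with values in a DVR, such that
\[
\nu(s)>0,\qquad\nu(t)>0,\qquad\nu(\fa)>d\,\nu(g).
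\]

\begin{step}\label{s2 main}
A deep point exists.
\end{step}

\begin{proof}[Proof of Step \ref{s2 main}]
We have $\delta\in\fm$, since otherwise the constant disc at $o$ would give a point of $D_1$.
Let $\Gamma$ be the base change of $S\to X$ to $k[[s,t]]$.
By Step \ref{s1 main}(3), $\bd(\Gamma)$ is nonzero modulo $s$.
Let $e$ be its order modulo $s$.
By Weierstrass preparation, $\Gamma$ truncates to a point of $Z_e(k[[s]])$.
Its generic point is good, because only closed points of $S$ map to $\Sing X$.
So its special point $z$ lies in $\ol Z_e(k)$, and $Q=t^e$ there.

Take $\sigma$ as in Step \ref{s1 main}(4), and regard $z$ as a constant point over $k[[\tau]]$.
Since $\delta$ divides $Q$, we have $\nu(Q^2)\geq\nu(\delta)\geq\nu(\fm)$.
The functions $\varphi_i(x,y)$ agree with $\Gamma^*\varphi_i$ modulo $Q^2$.
Hence $\nu(\fa)=\nu(\fm)>d\,\nu(g)$.
\end{proof}

\begin{step}\label{s3 main}
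There is a deep point $(z,\sigma)$ of degree $e\leq e_0$ such that $z$ has good generic point and $Q\equiv t^e\pmod\varpi$.
\end{step}

\begin{proof}[Proof of Step \ref{s3 main}]
Take a deep point whose degree $e$ is as small as possible.
Let $T$ be an irreducible component of $\ol Z_e\times_{\Spec k[s]}S$ which contains it, with the reduced structure.
Since $S\to\Spec k[s]$ is flat of relative dimension one, $T$ dominates a component $Z'$ of $\ol Z_e$, and $\dim T=\dim Z'+1$.

For an integer $m>d\,\nu(g)$, the ideal $\fb:=\fa+(s^m,t^m)$ satisfies $\nu(\fb)>\nu(g^d)$.
It has $n+r+3$ generators.
Lemma \ref{l Rees} therefore provides a deep point $(z,\sigma)$ of the same degree which dominates $T$, and whose closed point maps to a point $\xi\in T$ of codimension at most $n+r+3$.
In particular, $z$ has good generic point.
Let $z_0\in Z'$ be the image of $\xi$.
As $t=0$ at $\xi$, we have $\dim z_0=\dim\xi$.
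So $z_0$ has codimension at most $n+r+2$ in $Z'$.

Apply Lemma \ref{l localise}(1) to $z$.
Since $\nu(t)>0$, the factor $Q_2$ is a unit at $\sigma$, and passing from $Q$ to $Q_1$ does not change $\nu(\fa)$.
We obtain a deep point of degree $e'$, and hence $e'=e$ by minimality.
Thus $s=0$ and $Q=t^e$ at $z_0$.
Proposition \ref{p estimate} now gives
\[
\epsilon(e-1)=\epsilon\sum_iv_i(\delta)\leq\sum_iA_{X,B_0}(v_i)\leq n+r+1+n\deg G.
\]
This means that $e\leq e_0$.
\end{proof}

Let $V$ be the DVR over which this deep point is defined.
Write $s_0,t_0,w_0,g_0\in V$ for the values of $s,t,w,g$ at $\sigma$.
Note that $g_0\neq0$.

\begin{step}\label{s4 main}
There is a point $\widetilde\sigma\in S(V[[\tau]])$ which lies over $(s,t)=(s_0,\,t_0+g_0^2\tau)$ and specialises to $\sigma$ at $\tau=0$.
\end{step}

\begin{proof}[Proof of Step \ref{s4 main}]
The element $c:=(\partial P_0/\partial w)(s_0,t_0,w_0)$ divides $g_0$.
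After division by $cg_0$, the equation
\[
P_0(s_0,\ t_0+g_0^2\tau,\ w_0+g_0\omega)=0
\]
takes the form $\omega+\tau H_1+\omega^2H_2=0$ with $H_1,H_2\in V[\tau,\omega]$.
So it has a solution $\omega\in\tau V[[\tau]]$.
We have $\Lambda[1/g]=k[s,t,1/g][w]/P_0$, and $g(s_0,t_0+g_0^2\tau)$ is $g_0$ times a unit.
The solution thus defines a homomorphism $\Lambda\to V[[\tau]][1/g_0]$.
Its image is integral over the normal ring $V[[\tau]]$, and hence is contained in it.
\end{proof}

We can now reach a contradiction.
Let $\Gamma$ be a lift of $z$.
It is defined over $V[[t]]$, and the substitution $t=t_0+g_0^2\tau$ makes sense because $\nu(t_0)>0$.
Put
\[
\gamma:=\Gamma\circ\widetilde\sigma:\Spec V[[\tau]]\to X.
\]
By Lemma \ref{l localise}(2), $\gamma$ maps $\Spec V[[\tau]][1/\varpi]$ into $X_{\sm}$.

By Lemma \ref{l lift}, $\gamma^*\delta$ divides $Q(t_0+g_0^2\tau)$.
The latter is a polynomial in $\tau$ of degree $e$ with leading coefficient $g_0^{2e}$.
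Weierstrass preparation therefore gives
\[
\tau\,\gamma^*\delta=\varpi^jQ'\cdot(\text{a unit}),\qquad j\leq2e\,\nu(g_0),
\]
where $Q'$ is a distinguished polynomial of degree at most $e+1\leq e_0+1$.
By Lemma \ref{l distance}, the point $\gamma(0)$ satisfies
\[
\nu(\fm)\leq Nj\leq2e_0N\,\nu(g_0)=d\,\nu(g_0).
\]
On the other hand, $\gamma(0)=\Gamma(\sigma)$, and $\Gamma^*\varphi_i\equiv\varphi_i(x,y)\pmod{Q^2}$.
Hence $\nu(\fm)\geq\nu(\fa)>d\,\nu(g_0)$.
This contradiction proves the theorem.
\end{proof}

\subsection{Minimal log discrepancies and smooth surface germs}

\begin{cor}\label{c mld}
Let $(X,B)$ be a pair, and let $\eta\in X$ be a non-generic point at which $X$ is of uniformly klt type.
Then there is a prime divisor $E$ with centre $\eta$ such that
\[
A_{X,B}(\ord_E)\leq\dim\MO_{X,\eta}.
\]
\end{cor}

\begin{proof}
If $\dim X=1$, take $E=\eta$.
Otherwise, shrink $X$ around $\eta$ so that it is affine, some $(X,B_0)$ is uniformly klt, and both $K_X+B_0$ and $K_X+B$ are $\R$-linearly trivial.
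Apply Theorem \ref{t surjective} and Proposition \ref{p Krull} with $B_1:=B$.
\end{proof}

\begin{cor}\label{c germ}
Let $X$ be a normal variety which is of uniformly klt type at a closed point $o$.
Then there is a morphism $\Spec k[[\varpi,t]]\to X$ which sends the closed point to $o$ and every other point into $X_{\sm}$.
\end{cor}

\begin{proof}
We may assume that $\dim X\geq2$ and that we are in the situation of Theorem \ref{t surjective}, with $B_1=B_0$.
Then $o$ is the image of a closed point of some $D_e$.
Choose $z\in D_e(k[[\varpi]])$ which specialises to this point and has good generic point.
By Lemma \ref{l localise}(1), we may assume that $Q\equiv t^e\pmod\varpi$.
A lift $\Gamma$ of $z$ sends the closed point to $o$.
It maps $\{\varpi\neq0\}$ into $X_{\sm}$ by Lemma \ref{l localise}(2).
It also maps the generic point of $\{\varpi=0\}$ into $X_{\sm}$, because $\Gamma^*\delta$ divides $Q$.
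\end{proof}

\begin{rem}\label{r lc}
Let $(X',B')\to(X,B)$ be a crepant birational morphism of pairs, so that in particular $B'\geq0$.
Suppose that $X'$ is of uniformly klt type at a point $\eta'$ over $\eta$.
Since $\dim\MO_{X',\eta'}\leq\dim\MO_{X,\eta}$, Corollary \ref{c mld} at $\eta'$ implies (\ref{e conj}) at $\eta$.
Hence (\ref{e conj}) holds for every log canonical pair which has a $\Q$-factorial dlt modification admitting a log resolution.
\end{rem}

\end{document}
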